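\documentclass[oneside,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\s}[2]{\langle #1,#2\rangle}

\title{The Arithmetic Hadwiger Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Upper semicontinuous, translation invariant valuations on convex bodies are classified under invariance with respect to a discrete group. For a cocompact lattice in $\SL(n)$, $n\geq3$, only the Euler characteristic, the volume, and the affine surface area occur. For $\SL(n,\Z)$ there are $n-1$ further valuations, which lead from the affine surface area to the second Ehrhart coefficient. Under a growth condition, there are no others. In the plane this condition is not needed, and cusp forms of weight three enter the classification.
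\end{abstract}

\noindent{\small Mathematics subject classification: 52A20, 52B45, 52C07, 22E40}

\section{Introduction}

Let $\cK^n$ be the space of nonempty compact convex subsets of $\R^n$ with the Hausdorff metric, and let $\cP^n$ be the subspace of polytopes. A real function $\mu$ on one of these spaces is a valuation if
\[\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)\]
whenever $K\cup L$ is convex. Hadwiger \cite{Had} proved that the intrinsic volumes $V_0,\ldots,V_n$ span the continuous valuations which are invariant under rigid motions. The corresponding statement in affine geometry is due to Ludwig and Reitzner \cite{LR99}. Apart from the Euler characteristic $V_0$ and the volume $V_n$, it involves the affine surface area $\Omega$.

\begin{theorem}\label{LR}
Let $n\geq2$. The upper semicontinuous valuations on $\cK^n$ which are invariant under translations and $\SL(n)$ are the maps $c_0V_0+c_1V_n+c_2\Omega$ with $c_0,c_1\in\R$ and $c_2\geq0$.
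\end{theorem}

How much symmetry does such a classification need? Building on \cite{LR10}, Haberl and Parapatits \cite{HP14} removed the translations. Their centro-affine Hadwiger theorem describes the upper semicontinuous $\SL(n)$-invariant valuations on bodies with the origin in the interior, and it has Theorem \ref{LR} as a corollary. For other groups and for weaker regularity assumptions see \cite{Ale,HP16,Kno} and the survey \cite{Lud}.

These results use continuous families of linear symmetries. The affine surface area, however, also governs problems whose only linear symmetries are integer matrices. It determines the number and the limit shape of convex lattice polygons \cite{Bar}, and its degree of homogeneity $n(n-1)/(n+1)$ is the exponent in the sharp bounds for the number of vertices of lattice polytopes \cite{And,BL}. The Hadwiger theorem available for $\SL(n,\Z)$ is that of Betke and Kneser \cite{BK}. It characterizes the Ehrhart coefficients, but it concerns lattice polytopes only and so cannot detect curvature.

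In this paper we keep the translations and replace $\SL(n)$ by a lattice, that is, by a discrete subgroup of finite covolume. (One cannot give up both. For every continuous $g$ of compact support, the sum of $g(\|z\|_K)$ over $z\in\Z^n$ is a continuous $\SL(n,\Z)$-invariant valuation on bodies with the origin in the interior.) Up to translation, a body now has only countably many images. Nevertheless, a cocompact lattice forces invariance under the whole group.

\begin{theorem}\label{main1}
Let $n\geq3$ and let $\Gamma$ be a cocompact lattice in $\SL(n)$. A map $\mu:\cK^n\to\R$ is an upper semicontinuous, translation and $\Gamma$-invariant valuation if and only if
\[\mu=c_0V_0+c_1V_n+c_2\Omega\]
with $c_0,c_1\in\R$ and $c_2\geq0$.
\end{theorem}

For $\SL(n,\Z)$ the answer is different. Call a subspace $E$ rational if it is spanned by $E\cap\Z^n$, and write $\det E$ for the covolume of $E\cap\Z^n$ in $E$. Let $F(K,u)$ be the face of $K$ with outer normal $u$. Let $\Omega(K|E^\perp,\cdot)$ be the affine surface area of the projection of $K$ to $E^\perp$, computed in $E^\perp$ and regarded as a measure on unit normals. For $0\leq k\leq n-1$ define
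\[\Lambda_k(K)=\sum_{\substack{E\text{ rational}\\ \dim E=k}}(\det E)^{-\frac{2}{n-k+1}}\int_{S^{n-1}\cap E^\perp}V_k(F(K,u))\,d\Omega(K|E^\perp,u).\]
Then $\Lambda_0=\Omega$, while on lattice polytopes $\Lambda_{n-1}$ is twice the second highest Ehrhart coefficient. The valuations $\Lambda_1,\ldots,\Lambda_{n-2}$ appear to be new. They vanish on polytopes and on strictly convex bodies, and they measure the curved parts of the boundary which are ruled in rational directions.

As in the theory of automorphic forms, we impose a growth condition when the quotient is not compact. A \emph{$\rho$-box} is a congruent copy of $[0,\rho]^{n-1}\times[0,\rho^2]$; this is the shape of a small cap of the unit ball. Call $\mu$ \emph{tame} if there is a constant $C$ such that
\[\mu(K)-\mu(\{o\})\leq C\rho^{n-1}\]
whenever $K$ lies in a $\rho$-box and $0<\rho\leq1$.

\begin{theorem}\label{main2}
Let $n\geq2$. A map $\mu:\cK^n\to\R$ is a tame, upper semicontinuous, translation and $\SL(n,\Z)$-invariant valuation if and only if
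\[\mu=c_0V_0+c_1V_n+a_0\Lambda_0+\cdots+a_{n-1}\Lambda_{n-1}\]
with $c_0,c_1\in\R$ and $a_0,\ldots,a_{n-1}\geq0$. If tameness is not assumed, then such a representation still holds on all polytopes and all bodies of class $C^2_+$.
\end{theorem}

We have not been able to decide whether tameness can be omitted altogether for $n\geq3$. In the plane it can. There a further phenomenon occurs, which is the reason for the restriction $n\geq3$ in Theorem \ref{main1}: each holomorphic cusp form $\psi$ of weight three for $\Gamma$ gives rise to a continuous $\Gamma$-invariant valuation $\Phi_\psi$ (see Section \ref{examples}).

\begin{theorem}\label{main3}
Let $\Gamma$ be a cocompact lattice in $\SL(2)$ or a subgroup of finite index in $\SL(2,\Z)$. A map $\mu:\cK^2\to\R$ is an upper semicontinuous, translation and $\Gamma$-invariant valuation if and only if
\[\mu(K)=c_0V_0(K)+c_1V_2(K)+c_2\Omega(K)+\Phi_\psi(K)+\sum_z c(z)\frac{V_1(F(K,z))}{|z|}\]
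with $c_0,c_1\in\R$, $c_2\geq0$, and a cusp form $\psi$ of weight three for $\Gamma$. The sum is absent if $\Gamma$ is cocompact. Otherwise it extends over the primitive vectors of $\Z^2$, and $c(\gamma^{-t}z)=c(z)\geq0$ for all $\gamma\in\Gamma$.
\end{theorem}

As in \cite{HP14}, the first step is a classification on polytopes. For $\SL(n,\Z)$ it reads as follows.

\begin{theorem}\label{main4}
Let $n\geq2$. The locally bounded, translation and $\SL(n,\Z)$-invariant valuations on $\cP^n$ are the linear combinations of $V_0$, $\Lambda_{n-1}$, and $V_n$.
\end{theorem}

So of the $n+1$ valuations of Betke and Kneser, exactly three have such an extension to all polytopes.

In the proofs, ergodic theory takes the place of functional equations. Equidistribution lets us arrange many $\Gamma$-images of a small simplex in convex position, and this settles the case of polytopes. What is left of $\mu$ is nonnegative and can be distributed over the sphere of normals. Moore's ergodicity theorem identifies the absolutely continuous part of the resulting measure, the density of orbits of frames removes the singular part in generic directions, and the remaining directions produce $\Lambda_1,\ldots,\Lambda_{n-1}$. The ideas of packing small caps and of transplanting pieces of one boundary into another come from Ludwig and Reitzner \cite{LR99,LR10}, although their theorems are not used. The semicontinuity of $\Lambda_k$ is proved by Lutwak's method \cite{Lut}.

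\section{Preliminaries}

We refer to Schneider \cite{Sch} for convex geometry and to Gruber \cite{Gru} for the geometry of numbers. The unit ball is denoted by $B$, and $du$ is spherical Lebesgue measure. We write $a\lesssim b$ for $a\leq Cb$, where $C$ does not depend on the varying quantities. Throughout, $n\geq2$ and
\[\alpha=\frac{n(n-1)}{n+1},\qquad\text{so that}\quad n-2<\alpha<n-1.\]
We put $\mu(\emptyset)=0$. A valuation is locally bounded if it is bounded on the bodies contained in any given ball.

Let $h_K$ be the support function of $K\in\cK^n$ and $S(K,\cdot)$ its surface area measure. For almost all $u\in S^{n-1}$, the function $h_K$ has a second order Taylor expansion at $u$. Its Hessian on $u^\perp$ is denoted by $R_K(u)$, and $\det R_K$ is the density of the absolutely continuous part of $S(K,\cdot)$. If $h_K=h_L$ on a Borel set, then $R_K=R_L$ almost everywhere on that set. Put
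\[\Omega(K,\omega)=\int_\omega(\det R_K(u))^{\frac n{n+1}}\,du,\qquad\Omega(K)=\Omega(K,S^{n-1}).\]
In a space of dimension one, $\Omega(K,\cdot)$ is counting measure. A map $g\in\GL(n)$ acts on unit normals by $g*u=g^{-t}u/|g^{-t}u|$, and
\begin{equation}\label{covariance}
\Omega(gK,g*\omega)=|\det g|^{\frac{n-1}{n+1}}\,\Omega(K,\omega).
\end{equation}
Let $g\in\SL(n)$, $M=g^{-1}B$, and $A=g|_{u^\perp}$. Differentiating $h_M(u)=|g^{-t}u|=\det(A^tA)^{1/2}$ gives
\begin{equation}\label{ellipsoid}
R_M(u)=h_M(u)^{-1}(A^tA)^{-1},\qquad h_M(u)=(\det R_M(u))^{-\frac1{n+1}}.
\end{equation}
In particular, $R_M(u)$ depends only on $A$, and every positive definite map of $u^\perp$ arises in this way.

Valuations on $\cP^n$ satisfy the inclusion-exclusion principle. A nonnegative translation invariant valuation on $\cP^n$ which vanishes on lower dimensional polytopes is a multiple of the volume \cite{Had}. We also need the following results of McMullen \cite{McM77,McM89}. The second sentence is the separation theorem for the polytope algebra in its two highest degrees.

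\begin{theorem}\label{McMullen}
A translation invariant valuation on $\cP^n$ is a sum $\mu_0+\cdots+\mu_n$ of translation invariant valuations with $\mu_j(tP)=t^j\mu_j(P)$ for rational $t\geq0$. Here $\mu_n(P)$ is an additive function of $V_n(P)$, and $\mu_{n-1}(P)=\varphi(S(P,\cdot))$ for an additive function $\varphi$ on the space of finitely supported signed measures on $S^{n-1}$ with vanishing first moment.
\end{theorem}

The next theorem collects results of Moore \cite{Moo}, Eskin and McMullen \cite{EM}, and Margulis \cite[Chapter IX]{Mar}, in this order.

\begin{theorem}\label{lattices}
Let $\Gamma$ be a lattice in $\SL(n)$.
\begin{enumerate}[(i)]
\item If $H$ is a closed noncompact subgroup, then $\Gamma$ acts ergodically on $\SL(n)/H$.
\item As $a$ tends to infinity in $\SL(n)$, the image of the Haar probability measure of $\SO(n)$ under $\vartheta\mapsto\Gamma\vartheta a$ converges weakly to the invariant probability measure on $\Gamma\backslash\SL(n)$.
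\item If $n\geq3$, then $H^1(\Gamma,W)=0$ for each finite dimensional real representation $W$.
\end{enumerate}
\end{theorem}

Call $\Gamma$ \emph{integral} if it has finite index in $\SL(n,\Z)$. If $\Gamma$ is cocompact or integral, then so is $\Gamma^*=\{\gamma^{-t}:\gamma\in\Gamma\}$. The following theorem is due to Veech \cite{Vee} in the first case and to Dani and Raghavan \cite{DR} in the second.

\begin{theorem}\label{frames}
Let $W$ be a proper subspace of $\R^n$. Suppose that $\Gamma$ is cocompact, or that $\Gamma$ is integral and $W\cap\Z^n=\{o\}$. Then the restrictions $\gamma|_W$, $\gamma\in\Gamma$, are dense in the space of linear maps $W\to\R^n$.
\end{theorem}

To pass from $\SL(n,\Z)$ to a subgroup of finite index, note that the closure of the smaller orbit has interior points and apply Theorem \ref{lattices} (i).

For integral $\Gamma$, a vector $v\neq o$ is called \emph{generic} if $v^\perp\cap\Z^n=\{o\}$. For cocompact $\Gamma$, every $v\neq o$ is called generic. A hyperplane is generic if its normal is. A polytope is generic if it is $n$-dimensional and its facet normals are generic. A \emph{grid} is a face-to-face tiling of $\R^n$ by translates of a generic parallelepiped.

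\section{Proof of the Main Results}

We first check that the functionals in our theorems have the stated properties. Then we treat polytopes, localize the remaining part of a valuation, and determine it in generic and in rational directions. Unless stated otherwise, $\Gamma$ is cocompact or integral, and \emph{invariant} means invariant under translations and $\Gamma$.

\subsection{The Examples}\label{examples}

Let $E$ be a subspace of dimension $k\leq n-1$ and put $m=n-k$. Let $\Sigma$ be a connected component of $S^{n-1}\cap E^\perp$; it is a great sphere if $m\geq2$ and a point if $m=1$. Set
\[I_\Sigma(K)=\int_\Sigma V_k(F(K,u))\,d\Omega(K|E^\perp,u).\]
If $E$ is rational, we call $\Sigma$ a \emph{rational sphere} and put $\Lambda_\Sigma=(\det E)^{-2/(m+1)}I_\Sigma$. The group $\SL(n,\Z)$ is transitive on the rational spheres of each dimension.

\begin{lemma}\label{sufficiency}
Let $\Gamma$ be integral and let $c\geq0$ be a $\Gamma$-invariant function on the rational spheres. Then $\sum_\Sigma c(\Sigma)\Lambda_\Sigma$ is a tame, upper semicontinuous, and invariant valuation on $\cK^n$.
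\end{lemma}

\begin{proof}
If $K\cup L$ is convex, then $h_{K\cup L}=\max(h_K,h_L)$ and $h_{K\cap L}=\min(h_K,h_L)$. Near a direction $u$ with $h_K(u)\neq h_L(u)$, these are $h_K$ and $h_L$ in some order. If $h_K(u)=h_L(u)$, then the faces of $K\cup L$ and $K\cap L$ at $u$ are the union and the intersection of $F(K,u)$ and $F(L,u)$. For almost all such $u\in\Sigma$, the support functions of the four projections have the same Hessian. Hence $I_\Sigma$ is a valuation.

Write $b(u)=V_k(F(K,u))$ and $p=m/(m+1)$. For almost all $u\in\Sigma$ the face $F(K,u)$ is parallel to $E$. By Fubini's theorem, the absolutely continuous part of the restriction of $S(K,\cdot)$ to $\Sigma$ therefore has density $a=b\det R_{K|E^\perp}$. We claim that
\[I_\Sigma(K)=\int_\Sigma a^pb^{1-p}\,du=\inf_g\Big(p\int_\Sigma g\,dS(K,\cdot)+(1-p)\int_\Sigma g^{-m}b\,du\Big),\]
where $g$ is positive and continuous. One inequality is that of the arithmetic and geometric mean. For the other, truncate $((b+\varepsilon)/(a+\varepsilon))^{1-p}$ to the interval $[1/j,j]$, give it the value $1/j$ on a null set carrying the singular part, and apply Lusin's theorem. The first integral on the right is upper semicontinuous in $K$, because $\Sigma$ is closed and $S(K,\cdot)$ is weakly continuous. So is the second, by Fatou's lemma. Thus $I_\Sigma$ is upper semicontinuous.

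Passing from $K$ to $K+B$ does not change $b$ and replaces $\det R$ by $\det(R+\mathrm{id})\geq(\det R)^p$. Distinct spheres of equal dimension meet in null sets. So for any countable family of such spheres,
\begin{equation}\label{sum}
\sum_\Sigma I_\Sigma(K)\leq\cH^{n-1}(\partial(K+B)).
\end{equation}
The function $c$ is bounded, and only finitely many rational $E$ have $\det E$ below a given bound. Hence the series in the lemma converges uniformly on bounded sets, and its sum is an upper semicontinuous valuation.

Let $g\in\GL(n)$ have Jacobian $J$ on $E$. It induces a map of determinant $|\det g|/J$ on the quotient by $E$, and \eqref{covariance} gives
\begin{equation}\label{transform}
I_{g*\Sigma}(gK)=J^{\frac2{m+1}}|\det g|^{\frac{m-1}{m+1}}I_\Sigma(K).
\end{equation}
For $g\in\Gamma$ we have $J=\det(gE)/\det E$, which proves invariance. If $g$ maps the unit cube onto a $\rho$-box, then $J\leq\rho^k$ and $|\det g|=\rho^{n+1}$. The factor in \eqref{transform} is then at most $\rho^{n-1}$, and tameness follows from \eqref{sum}.
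\end{proof}

Now let $n=2$ and let $\psi$ be a cusp form of weight three for $\Gamma$. For $v=(a,b)\neq o$ put
\[f_\psi(v)=\operatorname{Re}\int_i^{a/b}\psi(z)(bz-a)\,dz,\]
where the path is the geodesic ray in the upper half-plane. The function $|\psi(z)|(\operatorname{Im}z)^{3/2}$ is bounded, and $|bz-a|=|v|(\operatorname{Im}z)^{1/2}e^{-s/2}$ at distance $s$ along the ray. So $f_\psi$ is continuous and homogeneous of degree one. For $\gamma\in\Gamma$, a substitution and Cauchy's theorem give
\begin{equation}\label{period}
f_\psi(\gamma v)-f_\psi(v)=\operatorname{Re}\int_{\gamma^{-1}i}^{i}\psi(z)(bz-a)\,dz,
\end{equation}
which is linear in $v$. Define
\[\Phi_\psi(K)=\int_{S^1}f_\psi(-u_2,u_1)\,dS(K,u).\]
On a polygon this is the sum of $f_\psi$ over the oriented edge vectors. These add up to zero, so $\Phi_\psi$ is a continuous invariant valuation by \eqref{period}.

The Eichler--Shimura theorem \cite[Theorem 8.4]{Shi} states that assigning to $\psi$ the class of the cocycle \eqref{period} is a real linear isomorphism onto the parabolic part of $H^1(\Gamma,(\R^2)^*)$. This part consists of the classes which vanish on each cyclic parabolic subgroup. If $-\mathrm{id}\in\Gamma$, both spaces are zero.

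\subsection{Polytopes}

\begin{lemma}\label{bounded}
An upper semicontinuous and translation invariant valuation $\mu:\cK^n\to\R$ is locally bounded.
\end{lemma}

\begin{proof}
The closed sets $\{\mu\geq-j\}$ cover the complete space $\cK^n$. By Baire's theorem and semicontinuity, $\mu$ is bounded near some polytope $P$. Thus, for some $\varepsilon>0$, the values $\mu(K+tP)$ with $K\subset\varepsilon B$ and $1\leq t\leq1+\varepsilon$ are bounded. By Theorem \ref{McMullen}, applied to $\mu(K+\cdot)$, they are given for rational $t\geq0$ by a polynomial of degree at most $n$. Interpolation bounds its value $\mu(K)$ at $t=0$. Larger bodies are reduced to translates of these by a bounded number of hyperplane cuts.
\end{proof}

The following lemma will be used twice. The number of images it provides is of the same order as for the group $\SL(n)$.

\begin{lemma}\label{packing}
Let $\Delta$ be an $n$-simplex and let $C$ be the cone which it spans at one of its vertices. For all small $t>0$ there are $N\gtrsim t^{-\alpha}$ maps $\phi_i(x)=t\gamma_ix+z_i$ with $\gamma_i\in\Gamma$ such that
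\[\phi_i\Delta\subset2B\qquad\text{and}\qquad\phi_j\Delta\subset\phi_i(C\setminus\Delta)\quad\text{for }j\neq i.\]
\end{lemma}

\begin{proof}
Assume that the vertex is $o$. Choose a nonempty, open, relatively compact set $O\subset\SL(n)$ such that $-e_n\in\operatorname{int}gC$ for all $g$ in its closure. Put $\rho=t^{n/(n+1)}$ and $A=\operatorname{diag}(\rho,\ldots,\rho,\rho^2)$, so that $t^{-1}A\in\SL(n)$. By Theorem \ref{lattices} (ii), the set of $\vartheta\in\SO(n)$ for which $t^{-1}\vartheta AO$ meets $\Gamma$ has measure bounded away from zero as $t\to0$. Given a large constant $s_0$, we therefore find $N\gtrsim\rho^{1-n}=t^{-\alpha}$ elements
\[\gamma_i=t^{-1}\vartheta_iAg_i\in\Gamma,\qquad g_i\in O,\]
such that the points $u_i=\vartheta_ie_n$ are $s_0\rho$-separated. Put $z_i=u_i$.

Let $x\in\phi_j\Delta$ and $s=|u_i-u_j|/\rho\geq s_0$. We have $|x-u_j|=O(\rho)$, $\s{x-u_j}{u_j}=O(\rho^2)$, and $\s{u_j-u_i}{u_i}=-s^2\rho^2/2$. Hence the first $n-1$ coordinates of $y=A^{-1}\vartheta_i^{-1}(x-u_i)$ are $O(s)$, and the last is $-s^2/2+O(s)$. If $s_0$ is large enough, then $y$ is long and points almost in the direction $-e_n$. So $y\in g_i(C\setminus\Delta)$, as required.
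\end{proof}

\begin{theorem}\label{polytopes}
A locally bounded invariant valuation $\mu:\cP^n\to\R$ is of the form
\[\mu=c_0V_0+c_1V_n+\Phi_\psi+\sum_uc(u)\Lambda_{\{u\}}.\]
The term $\Phi_\psi$ occurs only for $n=2$. The sum occurs only for integral $\Gamma$. It extends over the unit normals of rational hyperplanes, and $c$ is $\Gamma$-invariant.
\end{theorem}

\begin{proof}
Each component $\mu_j(P)$ from Theorem \ref{McMullen} is a fixed linear combination of the values $\mu(tP)$, $t=0,\ldots,n$. So $\mu_j$ is locally bounded and invariant. In particular, $\mu_0=c_0V_0$ and $\mu_n=c_1V_n$.

Let $1\leq j\leq n-2$, and let $\Delta$ be an $n$-simplex with a facet $F$. Apply Lemma \ref{packing} to the vertex opposite to $F$, with rational $t$, and let $P$ be the convex hull of the simplices $\phi_i\Delta$. The affine hull of $\phi_iF$ cuts exactly $\phi_i\Delta$ from $P$. If $P'$ is the polytope left after all these cuts, then
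\[\mu_j(P)-\mu_j(P')=Nt^j(\mu_j(\Delta)-\mu_j(F)).\]
The left side is bounded, whereas $Nt^j\to\infty$ as $t\to0$ because $j<\alpha$. Thus $\mu_j(\Delta)=\mu_j(F)$. Any two $n$-simplices are joined by a chain of simplices in which neighbours have a common facet. So $\mu_j$ is constant on the simplices of dimension $n$ and $n-1$, and by homogeneity the constant is zero. Every simplex of dimension $i<n$ is a section which splits an $(i+1)$-simplex into two simplices. Hence $\mu_j$ vanishes on all simplices, and by inclusion-exclusion $\mu_j=0$.

It remains to consider $\mu_{n-1}(P)=\varphi(S(P,\cdot))$. By Minkowski's existence theorem and the continuity of its solution, $\varphi$ is bounded on an open subset of the measures in its domain with a given finite, positively spanning support. Hence $\varphi$ is linear. Extend it linearly to all finitely supported measures and put $f(u)=\varphi(\delta_u)$. For each $u$ there are $a_i,b_i\in[1,2]$ such that $\delta_u+\sum_i(a_i\delta_{e_i}+b_i\delta_{-e_i})$ has vanishing first moment. The corresponding polytopes have bounded diameter, so $f$ is bounded on $S^{n-1}$.

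Extend $f$ to be positively homogeneous of degree one. Then $\mu_{n-1}(P)$ is the sum of $f$ over the area vectors of the facets of $P$, and these vectors transform under $\Gamma^*$. By invariance, $f\circ\gamma-f$ is linear for each $\gamma\in\Gamma^*$. For $n\geq3$ this cocycle is a coboundary by Theorem \ref{lattices} (iii).

For $n=2$, use edge vectors instead of area vectors, so that the group is $\Gamma$. If a parabolic element $\gamma$ fixes $v\neq o$, then $f\circ\gamma-f$ vanishes at $v$ and is therefore of the form $\ell\circ\gamma-\ell$ with $\ell$ linear. The same is true if $\gamma$ has eigenvalue $-1$, since then $\gamma-\mathrm{id}$ is invertible. So the class is parabolic, and it becomes zero after subtracting a suitable $\Phi_\psi$.

Changing $f$ by a linear function, we may now assume that $f$ is invariant. Since it is homogeneous and bounded on the sphere, it vanishes at each vector whose orbit accumulates at $o$. By Theorem \ref{frames} this leaves only the multiples of integer vectors, and only for integral $\Gamma$. If $z$ is primitive and $u=z/|z|$, then $\det u^\perp=|z|$. So the assertion holds with $c(u)=f(z)$, where $f$ is again read as a function of area vectors.
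\end{proof}

Together with Lemma \ref{sufficiency} and \eqref{sum}, this proves Theorem \ref{main4}.

\subsection{Localization}

Call an upper semicontinuous invariant valuation on $\cK^n$ \emph{reduced} if it vanishes on points and on generic polytopes. By Lemma \ref{bounded} and Theorem \ref{polytopes}, every upper semicontinuous invariant valuation becomes reduced after subtracting the continuous valuation $c_0V_0+c_1V_n+\Phi_\psi$. In this subsection, $\mu$ is reduced.

\begin{lemma}\label{reduced}
The valuation $\mu$ is nonnegative and vanishes on bodies contained in generic hyperplanes. If $v$ is generic, then $\mu(K+[o,v])=\mu(K)$ for all $K\in\cK^n$.
\end{lemma}

\begin{proof}
Generic polytopes are dense in $\cK^n$, so $\mu\geq0$. By Theorem \ref{frames}, a body in a generic hyperplane through $o$ has $\Gamma$-images converging to $\{o\}$. Thus $\mu$ vanishes on it. It follows that $\mu$ is additive under cuts by generic hyperplanes. Cutting along a fixed grid, and noting that cells contained in $L$ contribute nothing, we get
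\begin{equation}\label{area}
\mu(L)\lesssim\cH^{n-1}(\partial(L+B)),\qquad L\in\cK^n.
\end{equation}
The bodies $K+[-jv,o]$ and $K+[o,v]$ have convex union and intersection $K$. Therefore $\mu(K+[o,jv])=\mu(K)+jd$ for all $j\in\mathbb N$ and some $d\geq0$. Apply Theorem \ref{frames} to $\Gamma^*$ and choose $\gamma\in\Gamma$ such that $\gamma^{-t}$ multiplies all lengths in $v^\perp$ by factors between $\varepsilon$ and $2\varepsilon$. Then $|\gamma v|\lesssim\varepsilon^{n-1}$, and the projection of $\gamma K$ along $\gamma v$ has diameter $O(1/\varepsilon)$. Apply \eqref{area} to $\gamma(K+[o,jv])$, divide by $j$, and let $j\to\infty$. This gives $d\lesssim\varepsilon^{n-1}\varepsilon^{2-n}=\varepsilon$. Hence $d=0$.
\end{proof}

For any lattice $\Gamma$, an \emph{area measure for $\Gamma$} is a map assigning to each $K\in\cK^n$ a finite nonnegative Borel measure $\nu(K,\cdot)$ on $S^{n-1}$ such that the following hold.
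\begin{enumerate}[({A}1)]
\item $\nu(\gamma K+x,\gamma*\omega)=\nu(K,\omega)$ for $\gamma\in\Gamma$ and $x\in\R^n$.
\item If $h_K=h_L$ on an open set, then $\nu(K,\cdot)=\nu(L,\cdot)$ on this set.
\item For closed $\omega$, the function $\nu(\cdot,\omega)$ is upper semicontinuous.
\end{enumerate}
Adding a segment $[o,v]$ does not change $h_K$ on $\{u:\s uv<0\}$. So in statements which are local on the sphere, (A2) allows us to assume that $K$ has interior points.

\begin{lemma}\label{measure}
There is an area measure $\mu(K,\cdot)$ for $\Gamma$ which has total mass $\mu(K)$ and is additive under cuts of $K$ by generic hyperplanes.
\end{lemma}

\begin{proof}
For a closed convex set $A$, the value $\mu(A\cap Q)$ increases with the generic polytope $Q$. Let $\mu(A)$ be its supremum. This extension has the valuation property.

Suppose that $A+\R v=A$ with $v$ generic, and put $K=A\cap Q$. For $0\leq s\leq T$ we have $(K+[o,Tv])\cap(Q+sv)=K+sv$. For large $T$, two of these sets are separated by a generic hyperplane, so $\mu(K)=\mu(K+[o,Tv])\geq2\mu(K)$. Hence $\mu(A)=0$.

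Let $C$ be a cone spanned by finitely many generic vectors, and let $v$ be generic. By the last paragraph,
\begin{equation}\label{conecut}
\mu(K+C)=\mu(K+C+[0,\infty)v)+\mu(K+C-[0,\infty)v).
\end{equation}
In particular, $\mu(K+C)\leq\mu(K)$. Thus $\mu(D+C)=0$ if the body $D$ lies in a generic hyperplane. It follows that the valuation $K\mapsto\mu(K+C)$ is additive under generic cuts.

It is also upper semicontinuous. Indeed, cut $K+[0,\infty)v$ by the hyperplane $\s xv=h_K(v)+1$. One part is a body $T_vK$ which depends continuously on $K$. The other is $D+[0,\infty)v$, where $D$ is the section. Therefore $\mu(K+[0,\infty)v+C)=\mu(T_vK+C)$. By induction, $\mu(K+C)=\mu(T_{v_1}\cdots T_{v_r}K)$ if $v_1,\ldots,v_r$ span $C$.

Finitely many generic hyperplanes through $o$ divide $\R^n$ into closed $n$-dimensional cones $N$. Give $N$ the weight $\mu(K+N^\circ)$, where $N^\circ$ is the polar cone. By \eqref{conecut}, these weights are additive under refinement and have sum $\mu(K)$. The associated Riemann sums define a positive linear functional on $C(S^{n-1})$, and hence a measure $\mu(K,\cdot)$. It inherits additivity under generic cuts and (A1). It satisfies (A2) because $K+N^\circ$ depends only on the restriction of $h_K$ to $N$. Finally, let $\omega$ be closed and let $\omega'$ be the part of the sphere covered by the cones which meet $\omega$. Then
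\[\mu(K,\omega)\leq\sum_{N\cap\omega\neq\emptyset}\mu(K+N^\circ)\leq\mu(K,\omega').\]
So $\mu(\cdot,\omega)$ is an infimum of upper semicontinuous functions.
\end{proof}

\begin{lemma}\label{monotone}
\begin{enumerate}[(i)]
\item Let $K\subset L$, where $L$ has interior points. If $h_K=h_L$ on a Borel set $\omega$, then $\mu(K,\omega)\leq\mu(L,\omega)$.
\item If $Q$ is a generic polytope, then $\mu(K\cap Q,\cdot)$ is concentrated on $\omega_Q=\{u:F(K,u)\cap Q\neq\emptyset\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\omega$ is compact. Let $L_\varepsilon$ be the set of $x\in L$ with $\s xu\leq h_K(u)$ for all $u$ in the $\varepsilon$-neighbourhood of $\omega$. By (A2), $\mu(L_\varepsilon,\omega)=\mu(K,\omega)$. Each interior point of $L$ lies in $L_\varepsilon$ for small $\varepsilon$. So $L_\varepsilon\to L$, and (A3) applies.

(ii) Let a generic hyperplane cut $K$ into $K^+$ and $K^-$. On the open set $\{h_{K^+}<h_K\}$ we have $h_{K^-}=h_K$. By (A2) and additivity, $\mu(K^+,\cdot)$ vanishes there. Apply this successively to the facets of $Q$, and note that $\omega_Q=\{h_{K\cap Q}=h_K\}$.
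\end{proof}

\begin{lemma}\label{small}
We have $\mu(K)\lesssim t^\alpha$ for $K\subset tB$ and $t\leq1$. If $\Gamma$ is cocompact, then $\mu$ is tame.
\end{lemma}

\begin{proof}
Given $u_0\in S^{n-1}$, choose a simplex $\Delta\supset B$ with a facet in the hyperplane $\s x{u_0}=-2$, and let $C$ be its cone at the opposite vertex. For $u$ in an open neighbourhood $U$ of $u_0$ we have $\s xu<-1$ on $C\setminus\Delta$. Let $K\subset B$, take the maps $\phi_i$ from Lemma \ref{packing}, and let $L\subset2B$ be the convex hull of the bodies $\phi_iK$. On $\gamma_i*U$, the support function of $\phi_iK$ is strictly larger than that of any other $\phi_jK$. So these open sets are disjoint, and $N\mu(tK,U)\leq\mu(L)\lesssim1$. Finitely many sets $U$ cover the sphere, which proves the first assertion.

If $\Gamma$ is cocompact, then a $\rho$-box has a $\Gamma$-image of diameter $O(\rho^{(n+1)/n})$. This gives the second assertion.
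\end{proof}

The next lemma is the only place where tameness is used.

\begin{lemma}\label{domination}
If $\mu$ is tame, then there is a constant $C$ such that
\begin{equation}\label{key}
\mu(K,\omega)\leq C\,S(K+B,\omega)
\end{equation}
for all $K\in\cK^n$ and all Borel sets $\omega$. If $n=2$, this holds for sets of generic directions without the assumption of tameness.
\end{lemma}

\begin{proof}
Take a grid whose cells have a fixed shape and diameter $\rho$. Let $Q$ be a cell and let $\beta\subset S^{n-1}$ be a closed ball of radius $\rho$ which contains some $u_0\in\omega_Q$. Choose $x_0\in F(K,u_0)\cap Q$. If $|u-u_0|<3\rho$ and $x\in F(K\cap Q,u)$, then $\s{x_0-x}{u_0}\leq\s{x_0-x}{u_0-u}\leq3\rho^2$. By (A2),
\begin{equation}\label{cell}
\mu(K\cap Q,\beta)\leq\mu(L),\qquad\text{where }L=\{x\in K\cap Q:\s{x_0-x}{u_0}\leq3\rho^2\}.
\end{equation}
If $\mu$ is tame, the right side is $O(\rho^{n-1})$.

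Let $\omega$ be compact, and cover the sphere by such balls with bounded overlap. By Lemma \ref{monotone} (ii), only pairs $(Q,\beta)$ for which $u_0$ can be chosen in $\omega$ contribute to $\mu(K,\omega)$. Assign to each such pair the point $x_0+u_0\in\partial(K+B)$. Both $x_0$ and $u_0$ are $1$-Lipschitz functions of this point. Hence the balls of radius $\rho$ about the assigned points have bounded overlap. Each meets $\partial(K+B)$ in a set of area at least a constant times $\rho^{n-1}$. So $\mu(K,\omega)$ is at most a constant times the area of the $\rho$-neighbourhood, in $\partial(K+B)$, of the compact set of points with normal in $\omega$. Letting $\rho\to0$ proves \eqref{key}.

Let $n=2$. By Lemma \ref{small} we may assume that $\Gamma$ is integral. If $u$ is generic, Dirichlet's theorem gives infinitely many primitive $v\in\Z^2$ with $|\s vu|\lesssim1/|v|$. Choose $w\in\Z^2$ with $\det(v,w)=1$ and $|w|\lesssim|v|$; then also $|\s wu|\lesssim1/|v|$. Let $\beta$ have centre $u$ and radius $\rho=|v|^{-2}$. In the basis $v,w$, the body $L$ from \eqref{cell} has diameter $O(\rho/|v|+\rho^2|v|)=O(\rho^{3/2})$. As $\Gamma$ has finite index, the same is true of some $\Gamma$-image of $L$, and Lemma \ref{small} gives $\mu(L)\lesssim\rho$. The boundary points of $K$ with a normal in $\beta$ form an arc of length $S(K,\beta)$, which meets $O(1+S(K,\beta)/\rho)$ cells. So \eqref{key} holds, with a uniform constant, for arbitrarily small balls about each generic direction. The Besicovitch covering theorem completes the proof.
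\end{proof}

\subsection{Generic Directions}

In this subsection $\Gamma$ is an arbitrary lattice in $\SL(n)$, and $\nu$ is an area measure for $\Gamma$. The two lemmas will also be applied in quotients of $\R^n$.

\begin{lemma}\label{regular}
There is a constant $c\geq0$ such that the absolutely continuous part of $\nu(K,\cdot)$ is $c\,\Omega(K,\cdot)$ for every $K\in\cK^n$.
\end{lemma}

\begin{proof}
Let $\varphi_K$ be the density of this part. We first show that, for $K,L\in\cK^n$,
\begin{equation}\label{compare}
\varphi_K\leq\varphi_L\quad\text{almost everywhere on }\{R_K<R_L\},
\end{equation}
where $<$ means that the difference is positive definite. It suffices to prove $\nu(K,\omega)\leq\nu(L,\omega)$ for each compact subset $\omega$ of this set on which both measures are absolutely continuous.

Fix a closed neighbourhood $\omega'$ of $\omega$ and $\varepsilon>0$. For $u\in\omega$ and $\delta>0$ put $z=\nabla h_L(u)-\nabla h_K(u)+\delta u$. For $w\in u^\perp$,
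\[(h_{K+z}-h_L)(u+w)=\delta-q(w)+o(|w|^2),\qquad q(w)=\tfrac12\s{(R_L(u)-R_K(u))w}{w}.\]
Let $U^+$ be the set of directions of the vectors $u+w$ with $q(w)\leq(1+\varepsilon)\delta$, and define $U^-$ likewise by $q(w)<(1-\varepsilon)\delta$. For small $\delta$, the function $h_{K+z}-h_L$ is positive on $U^-$, negative near $\partial U^+$, and less than $\varepsilon$ on $U^+$. By Vitali's covering theorem, finitely many disjoint sets $U_i^+\subset\omega'$ of this kind cover $\omega$ up to a set of measure $\varepsilon$. The sets $U_i^-$ then cover $\omega$ up to measure $O(\varepsilon)$.

Replace $h_L$ on each $U_i^+$ by $\max(h_L,h_{K+z_i})$. The resulting homogeneous function is locally convex on $\R^n\setminus\{o\}$. So it is the support function of a body $L_\varepsilon$, and $L_\varepsilon\to L$ as $\varepsilon\to0$. By (A1) and (A2), $\nu(L_\varepsilon,\omega')\geq\nu(K,\bigcup_iU_i^-)$. By (A3) and absolute continuity on $\omega$ we obtain $\nu(L,\omega')\geq\nu(K,\omega)$. Shrinking $\omega'$ to $\omega$ proves \eqref{compare}.

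Let $Y$ be the manifold of pairs $(u,R)$, where $u\in S^{n-1}$ and $R$ is positive definite on $u^\perp$. The group $\SL(n)$ acts on $Y$ by $g(u,R_M(u))=(g*u,R_{gM}(g*u))$, where $M$ is an ellipsoid. On each fibre this is a congruence of quadratic forms, so it preserves the order and ratios of determinants. By \eqref{ellipsoid} the action is transitive, and the stabilizer of $(u,\mathrm{id})$ contains the noncompact group fixing $u^\perp$ pointwise. Hence $\Gamma$ is ergodic on $Y$.

Choose a countable, dense, $\Gamma$-invariant family $\mathcal E$ of ellipsoids and set
\[f(u,R)=\sup\{\varphi_M(u):M\in\mathcal E,\ R_M(u)<R\}.\]
By (A1) and \eqref{covariance}, the measurable function $f(u,R)(\det R)^{-n/(n+1)}$ is $\Gamma$-invariant almost everywhere. So it is almost everywhere equal to some $c\in[0,\infty]$. Since $f$ increases with $R$, for almost all $u$ we have $f(u,R)=c(\det R)^{n/(n+1)}$ for all $R$.

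Now compare $K$ with the members of $\mathcal E$ by means of \eqref{compare}. Almost everywhere, $\varphi_K(u)\leq f(u,R_K(u)+\varepsilon\,\mathrm{id})$ for all $\varepsilon>0$, and $\varphi_K(u)\geq f(u,R_K(u))$ if $R_K(u)$ is positive definite. The second inequality shows that $c<\infty$, and both together prove the lemma.
\end{proof}

\begin{lemma}\label{singular}
Let $G\subset S^{n-1}$ be a $\Gamma$-invariant Borel set such that, for each $u\in G$, the maps $\gamma|_{u^\perp}$, $\gamma\in\Gamma$, are dense among the linear maps $u^\perp\to\R^n$. Suppose that $\nu(K,\cdot)\leq C\,S(K+B,\cdot)$ on $G$ for all $K\in\cK^n$. Then each $\nu(K,\cdot)$ is absolutely continuous on $G$.
\end{lemma}

\begin{proof}
The Gauss map $N$ of $\partial(K+B)$ is Lipschitz. At almost every $x$ it has a derivative $W(x)$, which is symmetric with $0\leq W\leq\mathrm{id}$. Let $\gamma\in\Gamma$ and $M=\gamma^{-1}B$. The map $x\mapsto x-N(x)+\nabla h_M(N(x))$ sends $\partial(K+B)$ onto $\partial(K+M)$ and preserves normals. Moreover, $\gamma$ multiplies area elements with normal $u$ by $h_M(u)$. By (A1) and \eqref{ellipsoid}, for Borel sets $\omega\subset G$ we get
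\begin{equation}\label{contract}
\nu(K,\omega)\leq C\,S(\gamma K+B,\gamma*\omega)\leq C\int_{N^{-1}(\omega)}J\big(R_M(N(x)),W(x)\big)\,d\cH^{n-1}(x),
\end{equation}
where
\[J(R,W)=(\det R)^{-\frac1{n+1}}\,|\det(\mathrm{id}-W+RW)|.\]

Let $\omega$ be a null set. By the area formula, $N^{-1}(\omega)$ has a Borel subset $X$ of full measure on which $W$ exists, has the above properties, and is singular. For each $u\in\omega$ there is a unit vector $e\in u^\perp$ with $W(x)e=o$ for all $x\in X\cap N^{-1}(u)$. This is clear if the face $N^{-1}(u)$ is a point. Otherwise any $e$ parallel to the face will do, since $N$ is constant on it.

For $R=\mathrm{id}+Te\otimes e$ and $We=o$ we have $RW=W$, and thus $J(R,W)=(1+T)^{-1/(n+1)}$. By \eqref{ellipsoid} and the density assumption, $R$ is a limit of maps $R_{\gamma^{-1}B}(u)$. Let $\varepsilon>0$. Taking $T$ large, we find for each $u\in\omega$ an element $\gamma$ for which the integrand in \eqref{contract} is less than $\varepsilon$ on $X\cap N^{-1}(u)$. The set of those $u$ for which a given $\gamma$ has this property is coanalytic, hence universally measurable. Split $\omega$ accordingly into countably many disjoint parts and apply \eqref{contract} to each. This yields $\nu(K,\omega)\leq C\varepsilon\,\cH^{n-1}(\partial(K+B))$, and so $\nu(K,\omega)=0$.
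\end{proof}

\subsection{Rational Directions}

For a rational sphere $\Sigma\subset E^\perp$, let $\Sigma'$ be the set of $u\in\Sigma$ with $u^\perp\cap\Z^n=E\cap\Z^n$. It has full measure in $\Sigma$, and the countably many sets $\Sigma'$ form a partition of $S^{n-1}$.

\begin{lemma}\label{rational}
Let $\Gamma$ be integral and let $\mu$ be reduced. Suppose that $\mu$ is tame or that $n=2$. For each rational sphere $\Sigma\neq S^{n-1}$ there is a constant $c\geq0$ such that $\mu(K,\Sigma')=c\,I_\Sigma(K)$ for all $K\in\cK^n$.
\end{lemma}

\begin{proof}
Let $k=\dim E\geq1$ and $m=n-k$. We start with cylinders $L+D$, where $L\subset E^\perp$ is a convex body and $D\subset E$ is a polytope. Let $\omega\subset\Sigma$ be a Borel set. If $\mu$ is tame, then \eqref{key} gives
\begin{equation}\label{cylinderbound}
\mu(L+D,\omega)\leq C\,V_k(D)\,S(L+(B\cap E^\perp),\omega),
\end{equation}
with the surface area measure taken in $E^\perp$. So $\mu(L+D,\omega)=0$ if $\dim D<k$. For $n=2$ this also follows from (A2), because $\mu$ vanishes on points. By its construction, $\mu(\cdot,\omega)$ is a nonnegative translation invariant valuation. Hence
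\[\mu(L+D,\omega)=V_k(D)\,\nu(L,\omega)\]
for a measure $\nu(L,\cdot)$ on $\Sigma$. It inherits (A2) and (A3).

We claim that $\nu(L,\cdot)=c\,\Omega(L,\cdot)$ on $\Sigma'$. For $m=1$ this is immediate from (A2) and translation invariance. Let $m\geq2$. The elements $\gamma\in\Gamma$ which fix $E$ pointwise induce maps $\bar\gamma$ of $E^\perp\cong\R^n/E$. These form a subgroup $\bar\Gamma$ of finite index in the special linear group of the lattice $\Z^n|E^\perp$. Let $L$ have dimension $m$, and let $D_s\subset E$ be a centred cube of side $s$. There is an $s_0$ such that, for all $s>s_0$,
\[\bar\gamma L+D_{s-s_0}\subset\gamma(L+D_s)\subset\bar\gamma L+D_{s+s_0}.\]
The three support functions agree on $E^\perp$. Apply Lemma \ref{monotone} (i), divide by $s^k$, and let $s\to\infty$. This proves (A1), so $\nu$ is an area measure for $\bar\Gamma$. By Theorem \ref{frames} and \eqref{cylinderbound}, Lemma \ref{singular} applies in $E^\perp$ with $G=\Sigma'$. Lemma \ref{regular} now proves the claim. Thus
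\begin{equation}\label{cylinder}
\mu(L+D,\omega)=c\,V_k(D)\,\Omega(L,\omega),\qquad\omega\subset\Sigma'.
\end{equation}

Let $K$ be arbitrary and put $L=K|E^\perp$. We show that $\mu(K,\cdot)$ has density $c\,V_k(F(K,\cdot))$ with respect to $\Omega(L,\cdot)$ on $\Sigma'$. This is a local statement, so assume that $K$ has interior points. As $K\subset L+D$ for a large $D$, Lemma \ref{monotone} (i) and \eqref{cylinder} show that $\mu(K,\cdot)$ vanishes on null subsets of $\Sigma'$. For almost all $u\in\Sigma'$ we have $F(K,u)=y(u)+D(u)$ with $y(u)\in E^\perp$ and $D(u)\subset E$. By Lusin's theorem, it suffices to consider compact sets $\omega\subset\Sigma'$ on which $D(u)$ is defined and continuous.

Let $\varepsilon>0$. If $\omega$ has small diameter, there are polytopes $D^\pm\subset E$, with $D^-$ possibly empty, such that
\[D^-\subset D(u)\subset\operatorname{relint}D^+\quad\text{for all }u\in\omega,\qquad V_k(D^+)-V_k(D^-)<\varepsilon.\]
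Let $L^-$ be the closed convex hull of $y(\omega)$. Then $L^-+D^-\subset K$. Moreover $h_{L^-}=h_L$ on $\omega$, so $\Omega(L^-,\omega)=\Omega(L,\omega)$. On the other hand, $K\cap(E^\perp+D^+)$ has the same support function as $K$ in a neighbourhood of $\omega$, and it is contained in $L+D^+$. By (A2), Lemma \ref{monotone} (i), and \eqref{cylinder},
\[c\,V_k(D^-)\,\Omega(L,\omega)\leq\mu(K,\omega)\leq c\,V_k(D^+)\,\Omega(L,\omega).\]
Since $\varepsilon$ is arbitrary, the density is as claimed.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{general}
Let $\Gamma$ be cocompact or integral, and let $\mu:\cK^n\to\R$ be an upper semicontinuous invariant valuation. If $\Gamma$ is integral and $n\geq3$, assume that $\mu$ is tame. Then
\[\mu=c_0V_0+c_1V_n+c_2\Omega+\Phi_\psi+\sum_{\Sigma\neq S^{n-1}}c(\Sigma)\Lambda_\Sigma,\]
where $c_2\geq0$ and $c$ is a nonnegative $\Gamma$-invariant function on the rational spheres. The term $\Phi_\psi$ occurs only for $n=2$, and the sum only for integral $\Gamma$.
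\end{theorem}

\begin{proof}
We may assume that $\mu$ is reduced; for $n\geq3$ this does not affect tameness. By Lemmas \ref{small} and \ref{domination}, the estimate \eqref{key} holds on the set $G$ of generic directions. Theorem \ref{frames} and Lemmas \ref{regular} and \ref{singular} give $\mu(K,G)=c_2\Omega(K)$. If $\Gamma$ is cocompact, then $G=S^{n-1}$. Otherwise the complement of $G$ is the disjoint union of the sets $\Sigma'$ with $\Sigma\neq S^{n-1}$, and Lemma \ref{rational} gives $\mu(K,\Sigma')=c(\Sigma)\Lambda_\Sigma(K)$. The function $c$ is invariant by (A1) and \eqref{transform}.
\end{proof}

In view of Section \ref{examples}, this proves Theorems \ref{main1} and \ref{main3}. Since $\SL(2,\Z)$ contains $-\mathrm{id}$, it also proves the first assertion of Theorem \ref{main2}.

\begin{proof}[Proof of the second assertion of Theorem \ref{main2}]
Assume again that $\mu$ is reduced. By Theorem \ref{polytopes} and Lemma \ref{reduced}, it is a nonnegative multiple of $\Lambda_{n-1}$ on polytopes, where all other $\Lambda_k$ vanish. On bodies of class $C^2_+$ only $\Lambda_0$ is nonzero. By Lemma \ref{regular}, it therefore suffices to show that $\mu(K,\cdot)$ is absolutely continuous for such a body $K$.

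Let $\rho$ be small and $t=\rho^{(n+1)/n}$. Put $\Pi_u=\{x:|x|\leq\rho,\ |\s xu|\leq\rho^2\}$, and let $s(u)$ be the largest $s$ such that $sz\in\Pi_u$ for some $z\in\Z^n\setminus\{o\}$. By Mahler's transference theorem, $\Pi_u$ has an $\SL(n,\Z)$-image of diameter $O(s(u))$. On the ball of radius $2\rho$ about $u$, the support function of $K$ agrees with that of a cap of $K$ contained in a translate of $C\Pi_u$, where $C$ depends only on $K$. By Lemma \ref{small}, the ball of radius $\rho$ about $u$ thus has $\mu(K,\cdot)$-measure $O(s(u)^\alpha)$. If $\omega$ is compact and $\omega_\rho$ is its $\rho$-neighbourhood, then Fubini's theorem gives
\[\mu(K,\omega)\lesssim\rho^{1-n}\int_{\omega_\rho}s(u)^\alpha\,du=\int_{\omega_\rho}(s(u)/t)^\alpha\,du.\]
The measure of the set $\{s\geq\lambda t\}$ is at most a constant times
\[\sum_{0<|z|\leq\rho/(\lambda t)}\frac{\rho^2}{\lambda t|z|}\lesssim\frac{\rho^{n+1}}{(\lambda t)^n}=\lambda^{-n}.\]
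Since $\alpha<n$, we obtain $\mu(K,\omega)\lesssim\cH^{n-1}(\omega_\rho)^{1-\alpha/n}$. Let $\rho\to0$.
\end{proof}

\section{Corollaries}

We close with two special cases. The first concerns continuous valuations, for which no growth condition is required in any dimension.

\begin{theorem}
Let $\Gamma$ be cocompact or integral. For $n\geq3$, the continuous, translation and $\Gamma$-invariant valuations on $\cK^n$ are the linear combinations of $V_0$ and $V_n$. For $n=2$, each of them has a unique representation
\[c_0V_0+c_1V_2+\Phi_\psi\]
with $c_0,c_1\in\R$ and a cusp form $\psi$ of weight three for $\Gamma$.
\end{theorem}

\begin{proof}
By Theorem \ref{polytopes}, the representation holds on generic polytopes, and these are dense. For $n=2$ the three terms have different degrees of homogeneity. If $\Phi_\psi=0$, then $f_\psi$ is linear, so the cocycle \eqref{period} is a coboundary and $\psi=0$.
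\end{proof}

The second result characterizes each of the valuations $\Lambda_k$ by its degree. In particular, it singles out the affine surface area by means of integer matrices.

\begin{theorem}
Let $\mu:\cK^n\to\R$ be a tame, upper semicontinuous, translation and $\SL(n,\Z)$-invariant valuation which is homogeneous of degree $q$. Then, for some $c\in\R$ and $a\geq0$,
\[\mu=\begin{cases}
cV_0&\text{if }q=0,\\
a\Lambda_k&\text{if }q=n-2+\frac2{n-k+1}\text{ with }k\in\{0,\ldots,n-1\},\\
cV_n&\text{if }q=n,\\
0&\text{otherwise.}
\end{cases}\]
\end{theorem}

\begin{proof}
By \eqref{transform}, the valuation $\Lambda_k$ is homogeneous of degree $n-2+2/(n-k+1)$. It is positive on the product of a $k$-dimensional cube and an $(n-k)$-dimensional ball in complementary coordinate subspaces. So the $n+2$ valuations in Theorem \ref{main2} are nonzero and have distinct degrees, and at most one of them can occur in $\mu$.
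\end{proof}

\end{document}
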